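\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{xspace}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}{Observation}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GpI}{\textsc{GpI}\xspace}
\newcommand{\CPT}{\textup{CPT}\xspace}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
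\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title{Group isomorphism is not in Choiceless Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Qiao and Zhang recently showed that isomorphism of groups given by multiplication tables (\GpI) can be decided in polynomial time. Algebraic isomorphism tests choose bases, sections and direct decompositions arbitrarily. Combinatorial tests, such as Weisfeiler--Leman refinement, choose nothing. We prove that choices cannot be avoided: \GpI is not in Choiceless Polynomial Time with counting, even for $p$-groups of class 2. More precisely, a choiceless algorithm for groups of order $N$ must build structures of size $N^{\Omega((\log N)^{1/4})}$, however many steps it takes. Since generator enumeration is choiceless, the choiceless complexity of \GpI is quasi-polynomial.

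The same bound holds for extensions of $\Z_p^d$ by any fixed group $Q$ such that $\overline{\F}_pQ$ is wild. This gives an unconditional sense in which wild extensions are hard, as Grochow and Qiao suggested in 2015.

The proof has two parts. A commutator argument shows that a small choiceless computation sees only low-rank linear functionals on a certain group of automorphisms. A filling inequality for the Koszul complex, with matrix rank in place of volume, shows that such functionals cannot tell a split extension of modules from a non-split one.
\end{abstract}

\section{Introduction}

The group isomorphism problem \GpI asks whether two multiplication tables define isomorphic groups. For groups of order $N$, trying all images of a small generating set takes time $N^{\log N+O(1)}$ \cite{Mil78}. Faster algorithms have come from algebra. Following the outline of Cannon and Holt \cite{CH03}, Grochow and Qiao \cite{GQ15} lifted isomorphisms through a characteristic subgroup $\Z_p^d$ in polynomial time whenever the quotient $Q$ has a tame group algebra $\overline{\F}_pQ$. They suggested that wildness marks the point where \GpI becomes hard. Sun \cite{Sun23} later broke the $N^{\Theta(\log N)}$ barrier for $p$-groups of class 2 and exponent $p$, and Qiao and Zhang \cite{QZ26} have now given a polynomial-time algorithm for all groups. So wildness is no obstacle to polynomial time as such.

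Algorithms like that of \cite{GQ15} pick bases, sections and decompositions into indecomposables. The answer does not depend on these picks, but the computation does. A second line of work asks whether \GpI can be solved by treating all elements alike. Brachter and Schweitzer \cite{BS20} introduced the Weisfeiler--Leman (WL) algorithm for groups. They found that it easily distinguishes groups built from the graphs of Cai, F\"urer and Immerman \cite{CFI92}, which defeat it as a graph algorithm. As Grochow and Levet \cite{GL25} point out, this suggests that fixed-point logic with counting might already capture polynomial time on groups.

The standard general model of algorithms that make no choices is \emph{Choiceless Polynomial Time} with counting (\CPT), due to Blass, Gurevich and Shelah \cite{BGS99,BGS02}. A \CPT algorithm may count, and it may build arbitrary nested sets of input elements: subgroups, cosets, quotients, sets of partial isomorphisms, and so on. It may not select an element of a set, so it must process all of them in parallel. The model is strictly stronger than WL of every fixed dimension. It distinguishes the Cai--F\"urer--Immerman graphs over ordered base graphs \cite{DRR08}, and it has the same power as the Deep Weisfeiler--Leman framework for combinatorial isomorphism tests \cite{GSW21}. The general form of the question is therefore the following.

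\begin{problem}\label{prob:key}
Is \GpI in \CPT?
\end{problem}

We show that it is not. Our lower bound holds in a more generous model, defined in Section~\ref{sec:prelim}. A \emph{choiceless computation with $m$ variables} repeatedly replaces the current structure by a new one, defined from it in counting logic with $m$ variables. The number of steps and the lengths of the formulas are unrestricted, and the formulas may depend on the inputs to be separated. We charge only for the number of elements of the structures that are built.

\begin{theorem}\label{thm:main}
For every prime $p$ there is a constant $c>0$ such that, for infinitely many $N$, there are non-isomorphic $p$-groups $G,H$ of order $N$ with the following property. If $m,s\ge1$ and
\[
ms\le c\,(\log N)^{1/4},
\]
then no choiceless computation with $m$ variables separates $G$ from $H$, or the pair $(G,G)$ from the pair $(G,H)$, within size $N^s$. The groups have class $2$, and they have exponent $p$ if $p$ is odd.
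\end{theorem}

With a fixed number of variables, size $N^{\Omega((\log N)^{1/4})}$ is thus necessary. Size $N^{O(\log N)}$ is sufficient, because generator enumeration can try all tuples in parallel.

\begin{corollary}\label{cor:main}
For every prime $p$, isomorphism of $p$-groups of class $2$ is not in \CPT. Moreover, some isomorphism-invariant property of these groups is decidable in polynomial time but not in \CPT.
\end{corollary}

\begin{proof}
Suppose that a \CPT algorithm accepts all the pairs $(G,G)$ of Theorem~\ref{thm:main} and rejects all the pairs $(G,H)$. By Observation~\ref{obs:cpt} these pairs are separated with $O(1)$ variables within size $N^{O(1)}$. This is impossible for large $N$. For the second statement, apply the same argument to the property in Proposition~\ref{prop:ptime}, which holds for every $G$ and fails for every $H$.
\end{proof}

The groups in Theorem~\ref{thm:main} are extensions of an elementary Abelian group by $\Z_p^4$. All that matters about this quotient is that its group algebra is wild.

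\begin{theorem}\label{thm:wild}
Let $Q$ be a finite group and $p$ a prime such that $\overline{\F}_pQ$ is wild. Then the lower bound of Theorem~\ref{thm:main} holds, with $c$ depending on $Q$ and $p$, for non-isomorphic groups $G,H$ that are split extensions of a characteristic elementary Abelian $p$-subgroup by $Q$.
\end{theorem}

The hypothesis says that the Sylow $p$-subgroups of $Q$ are not cyclic, dihedral, semi-dihedral or generalized quaternion \cite[Theorem~4.4.4]{Ben98}. So Theorem~\ref{thm:wild} covers exactly the quotients excluded from the main theorem of \cite{GQ15}.

We now compare these results with earlier work. For groups, the closest published lower bound we know is that WL \emph{without} counting needs dimension $\Omega(\log N)$ on Abelian groups \cite{GL26}. Whether WL with counting solves \GpI in bounded dimension is recorded as open in \cite{GL25}. That algorithm corresponds to a choiceless computation with no steps at all.

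For general structures, lower bounds for \CPT go through \emph{supports}. The method is due to Blass, Gurevich and Shelah \cite{BGS99}. Dawar, Richerby and Rossman \cite{DRR08} extended it to counting and used it against sets of bounded rank; see also \cite{Ros10,Pag23}. Section~\ref{sec:strategy} is an algebraic version of their transfer argument, and the use of a locally solvable but unsolvable linear system goes back to \cite{CFI92}. We also recall a 2026 preprint of OpenAI \cite{OAI26}, which we cite from memory and have not been able to check. As we remember it, it separates \CPT from polynomial time on general structures, using linear equations on a three-dimensional grid and a non-Abelian automorphism group whose commutators force small supports. We claim neither that separation nor those two ideas as ours. No proof below depends on that preprint.

Lower bounds for general structures do not transfer to groups by the usual encodings. These turn a graph into a group of exponential order, in which a single element names an arbitrary linear combination of vertices. This is what makes the groups of \cite{BS20} easy. To withstand it, we measure the size of a support by matrix rank instead of cardinality. The grid is replaced by a finite field with three elements that satisfy no polynomial equation of low degree. The isoperimetric inequalities of the grid are replaced by a filling inequality for ranks (Lemma~\ref{lem:fill}). This construction and its analysis are the main new ingredients.

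\paragraph{Organization.} Section~\ref{sec:prelim} defines the model. Section~\ref{sec:strategy} gives a general method for producing two structures that it cannot separate. Section~\ref{sec:overview} describes our structures and reduces the lower bound for them to two propositions, which are proved in Sections~\ref{sec:supports} and~\ref{sec:torsor}. Section~\ref{sec:groups} turns the structures into groups. Section~\ref{sec:conclusion} contains a discussion and open questions.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} Throughout, $p$ is a fixed prime and $\F=\F_p$. Dimensions, ranks and traces are over $\F$, as are $\Hom$ and $\End$ when they have no subscript. Structures are finite and relational. A group is a structure with one ternary relation. A \emph{pair} $(\fA,\fB)$ of structures is their disjoint union, with a unary relation marking the first.

\paragraph{Choiceless computations.} Let $C^m$ be first-order logic with counting quantifiers $\exists^{\ge t}$, restricted to $m$ variables. An \emph{interpretation with $m$ variables} $I$, of dimension $d$, consists of $C^m$-formulas $\delta(\bar y)$, $\eta(\bar y,\bar y')$, and $\rho(\bar y_1,\dots,\bar y_r)$ for each $r$-ary relation of the output. Here each barred symbol is a $d$-tuple of variables, so $2d\le m$ and $rd\le m$. It applies to a structure $\fA$ if $\eta$ defines an equivalence relation on the tuples that satisfy $\delta$. The elements of $I(\fA)$ are the equivalence classes, and its relations are the images of the relations defined by the formulas $\rho$. Every group acting on $\fA$ by automorphisms acts on $I(\fA)$ by automorphisms.

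\begin{definition}
A \emph{choiceless computation with $m$ variables} is a finite sequence $I_1,\dots,I_t$ of interpretations with $m$ variables. Its \emph{stages} on input $\fA$ are $\fA$, $I_1(\fA)$, $I_2(I_1(\fA))$, and so on. It \emph{separates} $\fA$ from $\fB$ \emph{within size} $B$ if all stages on both inputs have at most $B$ elements, and the two last stages disagree on some sentence of $C^m$.
\end{definition}

The following characterization is all that we need about \CPT.

\begin{theorem}[Gr\"adel, Kaiser, Pakusa and Schalth\"ofer \cite{GKPS15}]\label{thm:pil}
A class of structures is decidable in \CPT if and only if it is decided by a program of the following form. Apply one fixed interpretation to the input, apply a second fixed interpretation repeatedly until a fixed sentence holds, and then evaluate another fixed sentence. All formulas are first-order with H\"artig's equicardinality quantifier. The number of steps and the sizes of the stages are bounded by a polynomial in the size of the input.
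\end{theorem}

\begin{observation}\label{obs:cpt}
For every class in \CPT there are constants $m,s$ with the following property. Any two structures of the same size $N\ge2$, exactly one of which is in the class, are separated by a choiceless computation with $m$ variables within size $N^s$.
\end{observation}

\begin{proof}
Run the program of Theorem~\ref{thm:pil} on both inputs. Stop at the first stage where one run halts or exceeds its size bound. All stages so far have polynomial size, since an interpretation raises the size to at most a fixed power. The last two stages differ in size or disagree on one of the two fixed sentences. On structures of bounded size, equicardinality is a finite disjunction of counting statements. The equivalence relation generated by a formula is then also definable with a bounded number of variables. So all formulas of the program can be written in $C^m$, with $m$ independent of $N$.
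\end{proof}

\paragraph{Modules.} The algebra $\overline{\F}Q$ is \emph{wild} if there is a bimodule over $\overline{\F}Q$ and the free algebra $\overline{\F}\langle X,Y\rangle$, free of finite rank over the latter, such that tensoring with it preserves indecomposability and non-isomorphism of finite-dimensional modules \cite[Section~4.4]{Ben98}. We use one standard fact about extensions.

\begin{lemma}\label{lem:end}
If $0\to M'\to M\to M''\to0$ is a non-split exact sequence of finite-dimensional modules over an $\F$-algebra $\Lambda$, then $\dim\End_\Lambda(M)<\dim\End_\Lambda(M'\oplus M'')$.
\end{lemma}

\begin{proof}
Write $h(\cdot,\cdot)=\dim\Hom_\Lambda(\cdot,\cdot)$. Left exactness gives $h(M,M)\le h(M',M)+h(M'',M)$, and $h(U,M)\le h(U,M')+h(U,M'')$ for every $U$. The last inequality is strict for $U=M''$, because the identity of $M''$ does not lift to $M$.
\end{proof}

\paragraph{The Koszul complex.} Let $A=\F[X_1,X_2,X_3]$. Let $L$ be a finite field extension of $\F$, regarded as an $A$-module by letting $X_i$ act as an element $x_i\in L$. For an $A$-module $M$, define commuting operators on $\Hom(L,M)$ by
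\[
(\partial_iT)(v)=X_i\,T(v)-T(x_iv)\qquad(i=1,2,3).
\]
We call the elements of $\Hom(L,M)^3$ \emph{triples}. With $\epsilon_{ijh}$ the usual alternating symbol, put
\[
(\grad Y)_i=\partial_iY,\qquad(\curl T)_i=\sum_{j,h}\epsilon_{ijh}\,\partial_jT_h,\qquad\dv T=\sum_i\partial_iT_i .
\]
Then $\curl\grad=0$ and $\dv\curl=0$. All three operators commute with $A$-linear maps $M\to M'$. If $M=A^r$, the \emph{degree} of a map or triple is the largest total degree of a coordinate of one of its values.

\begin{lemma}\label{lem:koszul}
Let $T\in\Hom(L,A^r)^3$ have degree at most $d$. If $\curl T=0$, then $T=\grad Y$ for some $Y$ of degree less than $d$. If $\dv T=0$, then $T=\curl T'$ for some $T'$ of degree less than $d$.
\end{lemma}

\begin{proof}
The space $\Hom(L,A^r)$ is a free graded $A$-module, and $\partial_i$ is multiplication by $X_i$ plus an operator that preserves degree. So the degree-$d$ part of $T$ is a cycle, in homological degree $2$ or $1$, of the ordinary Koszul complex of $X_1,X_2,X_3$. That complex is exact in positive homological degrees \cite[Corollary~17.5]{Eis95}. Hence this part is the ordinary Koszul boundary of a homogeneous element of degree $d-1$, and it is zero if $d=0$. Subtract the gradient or curl of that element from $T$, and use induction on $d$.
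\end{proof}

\section{The twisting strategy for Problem~\ref{prob:key}}\label{sec:strategy}

The strategy is to modify a structure by an element of its automorphism group that exists only locally. A computation that sees only a small part of this element behaves as though the modification were an isomorphism.

Let $K$ be a finite $\F$-vector space. Suppose that its dual $K^*$ has a \emph{norm}, that is, a non-negative function with $\|0\|=0$ and $\|b+b'\|\le\|b\|+\|b'\|$. For a subspace $\cS\le K^*$, put $\|\cS\|=\max_{b\in\cS}\|b\|$. Then $\|\cS+\cS'\|\le\|\cS\|+\|\cS'\|$. The dimension of $\cS$ plays no role.

If $K$ acts on a finite set, the \emph{support} $\supp(a)\le K^*$ of an element $a$ is the annihilator of its stabilizer. The stabilizer is then $\supp(a)^\perp$. Since $K$ is Abelian, the support is constant on each orbit $O$, and we write it as $\supp(O)$. The support of a tuple is the sum of the supports of its entries. The \emph{width} of the set is the maximum of $\|\supp(a)\|$. A \emph{$K$-structure} is a structure on which $K$ acts by automorphisms.

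\begin{definition}
A \emph{local torsor} $\cP$ of \emph{radius} $k$ consists of the following data.
\begin{enumerate}
\item For each $\cS\le K^*$ with $\|\cS\|\le k$, a non-empty set $\cP(\cS)$ on which $K$ acts transitively with stabilizer $\cS^\perp$.
\item For each inclusion $\cS\le\cS'$ of such subspaces, a $K$-equivariant restriction map $\cP(\cS')\to\cP(\cS)$. These maps are compatible with composition, and they are the identity when $\cS=\cS'$.
\end{enumerate}
\end{definition}

The restriction maps are automatically surjective. For the rest of this section, fix $\cP$ and numbers $m,w$ with $mw\le k$. All $K$-structures have width at most $w$ and relations of arity at most $m$.

The elements of the \emph{twist} $\fA^\cP$ of a $K$-structure $\fA$ are the $K$-orbits of pairs $(a,\alpha)$, where $a\in\fA$ and $\alpha\in\cP(\supp(a))$. If $\alpha\in\cP(\cS)$ and $\cS\ge\supp(a)$, we write $a^\alpha$ for the orbit of the pair formed by $a$ and the restriction of $\alpha$. For a tuple $\bar a$ we form $\bar a^\alpha$ entry by entry. Let $O^\cP$ be the part of the twist that comes from an orbit $O$.

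\begin{observation}\label{obs:twist}
\begin{enumerate}
\item If $\alpha\in\cP(\cS)$ and $\cS\ge\supp(O)$, then $a\mapsto a^\alpha$ is a bijection $O\to O^\cP$.
\item Every tuple of length at most $m$ in $\fA^\cP$ has the form $\bar a^\alpha$ with $\alpha\in\cP(\supp(\bar a))$. The pair $(\bar a,\alpha)$ is unique up to the action of $K$.
\end{enumerate}
\end{observation}

\begin{proof}
The first claim holds because $K$ is transitive on both $O$ and $\cP(\supp(O))$, with the same stabilizer. For the second, let the entries lie in $O_1^\cP,\dots,O_r^\cP$. The space $\cS=\sum_i\supp(O_i)$ has norm at most $mw$. By the first claim, each $\alpha\in\cP(\cS)$ determines a unique $\bar a$. Replacing $\alpha$ by $\kappa\alpha$, for $\kappa\in K$, replaces $\bar a$ by $\kappa\bar a$.
\end{proof}

We declare that a relation holds on $\bar a^\alpha$ in $\fA^\cP$ if and only if it holds on $\bar a$ in $\fA$. This is well defined because the relations of $\fA$ are $K$-invariant. The next two lemmas show that twisting preserves formulas and commutes with interpretations.

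\begin{lemma}\label{lem:formula}
Let $\psi$ be a $C^m$-formula, $\bar a$ an assignment to its free variables, and $\alpha\in\cP(\supp(\bar a))$. Then $\fA\models\psi(\bar a)$ if and only if $\fA^\cP\models\psi(\bar a^\alpha)$.
\end{lemma}

\begin{proof}
We use induction on $\psi$. Atomic formulas are covered by the definition and by Observation~\ref{obs:twist}, and Boolean connectives are immediate. Let $\psi=\exists^{\ge t}y\,\chi$. Then $\bar a$ has at most $m-1$ entries. For each orbit $O$, we may therefore extend $\alpha$ to some $\alpha_O\in\cP(\supp(\bar a)+\supp(O))$. The maps $a'\mapsto(a')^{\alpha_O}$, for $a'\in O$, combine to a bijection $\fA\to\fA^\cP$. Since $\bar a^{\alpha_O}=\bar a^\alpha$, the induction hypothesis shows that this bijection matches the witnesses of $\chi(\bar a,y)$ with those of $\chi(\bar a^\alpha,y)$.
\end{proof}

\begin{lemma}\label{lem:interp}
Let $I$ be an interpretation with $m$ variables that applies to $\fA$, and suppose that $I(\fA)$ also has width at most $w$. Then $I$ applies to $\fA^\cP$, and $I(\fA^\cP)\cong I(\fA)^\cP$.
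\end{lemma}

\begin{proof}
Write $[\bar a]$ for the class of $\bar a$ in $I(\fA)$, and note that $\supp([\bar a])\le\supp(\bar a)$. By Lemma~\ref{lem:formula}, the tuples of $\fA^\cP$ that satisfy $\delta$ are the tuples $\bar a^\alpha$ with $\fA\models\delta(\bar a)$. Send $\bar a^\alpha$ to $[\bar a]^\alpha$. This is well defined by Observation~\ref{obs:twist}(2). It is onto $I(\fA)^\cP$ because restriction is surjective.

Since $2d\le m$, any two such tuples can be written as $\bar a^\alpha$ and $\bar a'^{\,\alpha}$ with a common $\alpha$. By Lemma~\ref{lem:formula} they satisfy $\eta$ if and only if $[\bar a]=[\bar a']$. By Observation~\ref{obs:twist}(1), this holds if and only if $[\bar a]^\alpha=[\bar a']^\alpha$. So $\eta$ defines exactly the fibers of our map. Likewise, for each formula $\rho$, the tuples satisfying $\rho$ in $\fA^\cP$ are the $(\bar a_1^\alpha,\dots,\bar a_r^\alpha)$ with $\fA\models\rho(\bar a_1,\dots,\bar a_r)$. Their images form the corresponding relation of $I(\fA)^\cP$.
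\end{proof}

Induction on the number of steps gives the criterion that we will use.

\begin{proposition}\label{prop:criterion}
Let $\cP$ have radius at least $mw$. If every stage of a choiceless computation with $m$ variables on input $\fA$ has width at most $w$, then the computation does not separate $\fA$ from $\fA^\cP$.
\end{proposition}

\section{Overview of the construction}\label{sec:overview}

To use Proposition~\ref{prop:criterion} we need two things. Every small computation must have small width, and there must be a local torsor of large radius that changes the isomorphism type.

Let $\ell$ be a large integer, and put
\[
n=\ell^3,\qquad k=\lfloor n^{1/4}/8\rfloor .
\]
We assume that $k\ge16$. Note that $3k<\ell$. Let $L=\F(x)$ be the field with $p^n$ elements, and put
\[
x_0=1,\qquad x_1=x,\qquad x_2=x^{\ell},\qquad x_3=x^{\ell^2}.
\]
For $g\in A$, write $g(\mathbf x)=g(x_1,x_2,x_3)$. Distinct monomials of degree less than $\ell$ evaluate to distinct powers $x^j$ with $j<n$. Therefore
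\begin{equation}\label{eq:generic}
g(\mathbf x)\ne0\quad\text{for every non-zero $g\in A$ of degree less than $\ell$.}
\end{equation}

Let $\cE=\End(L)$. On $\cE$ the operator $\partial_i$ is the commutator with multiplication by $x_i$. Give $\cE$ the pairing $\langle Y,Y'\rangle=\tr(YY')$, and extend it to $\cE^3$ by summing over the coordinates. Since $\langle\partial_iY,Y'\rangle=-\langle Y,\partial_iY'\rangle$, we have $\langle T,\curl\psi\rangle=\langle\curl T,\psi\rangle$. Put
\[
K=\curl(\cE^3).
\]
We identify $K^*$ with a second copy of $\curl(\cE^3)$, by letting $b=\curl T$ act on $\varphi=\curl\psi$ as
\[
b(\varphi)=\langle T,\varphi\rangle=\langle b,\psi\rangle .
\]
The two expressions show that this pairing is well defined and non-degenerate. The norm of a triple $b\in\cE^3$ is the dimension of the span of its values:
\[
\|b\|=\dim(\im b_1+\im b_2+\im b_3).
\]

\paragraph{The structures.} Let $E=L^3\oplus L\oplus L^4$. Write its elements as $e=(u,v,z)$, with $u=(u_1,u_2,u_3)$ and $z=(z_0,z_1,z_2,z_3)$. For $\gamma\in\cE$, let $\cR_\gamma\le E^4$ be the space of tuples $(e^0,e^1,e^2,e^3)$, with $e^i=(u^i,v^i,z^i)$, that satisfy
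\begin{align}
v^i&=x_iv^0 &&(0\le i\le3),\label{eq:R1}\\
z^i_j&=z^j_i &&(0\le i,j\le3),\label{eq:R2}\\
\sum_{i=1}^3\bigl(x_iu^0_i-u^i_i\bigr)&=\gamma(v^0).\label{eq:R3}
\end{align}
Then $\dim E=8n$ and $\dim\cR_\gamma=n+10n+11n=22n$. The structure $\fA_\gamma$ has universe $E$ and two relations: the graph of addition, and $\cR_\gamma$.

Regard a triple $\varphi\in\cE^3$ as a map $L\to L^3$, and put
\[
\kappa_\varphi(u,v,z)=(u+\varphi(v),v,z).
\]
On a tuple satisfying \eqref{eq:R1}, this map adds $(\dv\varphi)(v^0)$ to the left side of \eqref{eq:R3}. Since $\dv\curl=0$, the group $K$ acts on $\fA_0$ by automorphisms. Every divergence is a sum of commutators and has trace zero. So if $\tr\gamma\ne0$, then
\begin{equation}\label{eq:system}
\dv\varphi=\gamma
\end{equation}
has no solution. This linear system is what will make our groups non-isomorphic. The coordinates $z$ play no part in it. They are there to supply more automorphisms.

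\begin{proposition}\label{prop:support}
There is a group $\Gamma$ of automorphisms of $\fA_0$, containing $K$, such that every non-empty finite $\Gamma$-set $\Omega$ has width at most $(2/n)\log_p|\Omega|$.
\end{proposition}

\begin{proposition}\label{prop:torsor}
For every $\gamma\in\cE$ there is a local torsor $\cP$ of radius $k$ with $\fA_0^\cP\cong\fA_\gamma$.
\end{proposition}

Together they give the lower bound for the structures $\fA_\gamma$.

\begin{theorem}\label{thm:linear}
Let $m\ge4$ and $mw\le k$. No choiceless computation with $m$ variables separates $\fA_0$ from $\fA_\gamma$, or $(\fA_0,\fA_0)$ from $(\fA_0,\fA_\gamma)$, within size $p^{wn/2}$.
\end{theorem}

\begin{proof}
The group $\Gamma$ acts on every stage of a computation on $\fA_0$. If the stages have at most $p^{wn/2}$ elements, then they have width at most $w$, by Proposition~\ref{prop:support}. Now apply Propositions~\ref{prop:criterion} and~\ref{prop:torsor}.

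For pairs, let $\Gamma$ act on the second component of $(\fA_0,\fA_0)$ and fix the first pointwise. Fixed points have support $0$, and $\cP(0)$ is a single point. So the twist is $(\fA_0,\fA_\gamma)$, and the same argument applies.
\end{proof}

\section{Automorphisms and bounds on supports}\label{sec:supports}

In this section we prove Proposition~\ref{prop:support}. An Abelian group has large subgroups with arbitrary annihilators, so $K$ by itself cannot give such a bound. We therefore realize $K$ by commutators.

For $Y\in\cE$ and $Z\in\cE^3$, define linear automorphisms of $E$ by
\begin{align*}
\sigma_Y(u,v,z)&=\bigl(u,\ v,\ z+(Y(x_jv))_{j=0}^3\bigr),\\
\tau_Z(u,v,z)&=\bigl(u+\lambda_Z(z),\ v,\ z\bigr),\qquad
\lambda_Z(z)_i=\sum_{j,h=1}^3\epsilon_{ijh}\bigl(x_jZ_h(z_0)-Z_h(z_j)\bigr).
\end{align*}
The maps $Y\mapsto\sigma_Y$ and $Z\mapsto\tau_Z$ are homomorphisms from the additive groups $\cE$ and $\cE^3$. Write $ZY=(Z_1Y,Z_2Y,Z_3Y)$.

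\begin{lemma}\label{lem:comm}
The maps $\sigma_Y$ and $\tau_Z$ are automorphisms of $\fA_0$, and
$\tau_Z\sigma_Y\tau_Z^{-1}\sigma_Y^{-1}=\kappa_{\curl(ZY)}$.
\end{lemma}

\begin{proof}
Take a tuple in $\cR_0$. The map $\sigma_Y$ adds $Y(x_jx_iv^0)$ to $z^i_j$. This is symmetric in $i$ and $j$, so \eqref{eq:R2} is preserved. The map $\tau_Z$ adds
\[
\sum_{i,j,h=1}^3\epsilon_{ijh}\Bigl(x_ix_jZ_h(z^0_0)-x_iZ_h(z^0_j)-x_jZ_h(z^i_0)+Z_h(z^i_j)\Bigr)
\]
to the left side of \eqref{eq:R3}. By \eqref{eq:R2}, the expression in parentheses is symmetric in $i$ and $j$. The terms for $(i,j,h)$ and $(j,i,h)$ therefore cancel, in every characteristic. The remaining equations are unaffected.

Finally, $\tau_Z\sigma_Y$ and $\sigma_Y\tau_Z$ differ only in the $u$-coordinate. The difference is $\lambda_Z$ applied to $(Y(x_jv))_j$, and its $i$th entry is
\[
\sum_{j,h}\epsilon_{ijh}\bigl(x_jZ_hY(v)-Z_hY(x_jv)\bigr)=\curl(ZY)_i(v).\qedhere
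\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:support}]
Let $\Gamma$ be generated by $K$ and all the maps $\sigma_Y$ and $\tau_Z$. Fix $a\in\Omega$. The sets
\[
\mathcal Y=\{Y:\sigma_Ya=a\}\le\cE,\qquad\mathcal Z=\{Z:\tau_Za=a\}\le\cE^3
\]
are subgroups of index at most $|\Omega|$. So they are subspaces of codimension at most $\log_p|\Omega|$.

Let $b\in\supp(a)$, and consider the bilinear form
\[
B(Y,Z)=b(\curl(ZY))=\langle b,ZY\rangle=\sum_h\tr(Yb_hZ_h)
\]
on $\cE\times\cE^3$. If $Y\in\mathcal Y$ and $Z\in\mathcal Z$, then $\kappa_{\curl(ZY)}$ fixes $a$, by Lemma~\ref{lem:comm}. Hence $B$ vanishes on $\mathcal Y\times\mathcal Z$, and its rank is at most $2\log_p|\Omega|$. On the other hand, $B(Y,\cdot)=0$ if and only if $Y$ vanishes on $\im b_1+\im b_2+\im b_3$. So the rank of $B$ is exactly $n\|b\|$.
\end{proof}

\section{Filling bounds and the local torsor}\label{sec:torsor}

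In this section we prove Proposition~\ref{prop:torsor}. A solution $\varphi$ of \eqref{eq:system} would give a functional $T\mapsto\langle T,\varphi\rangle$ on $\cE^3$, taking the value $-\langle Y,\gamma\rangle$ at $\grad Y$. We imitate this functional on each subspace of $K^*$ of small norm. The prescribed values are inconsistent globally, because $\grad(\mathrm{id})=0$ while $\langle\mathrm{id},\gamma\rangle$ may be non-zero. We will show that only maps $Y$ of small rank are ever needed.

\subsection{Small subspaces lift to free modules}

Let $S\le L$ be an $\F$-subspace, and put $X_0=1$. A \emph{relation} of $S$ is an element $\sum_{i=0}^3X_i\otimes v_i$ of $A\otimes S$ such that $\sum_{i=0}^3x_iv_i=0$. We identify $S$ with $1\otimes S$.

\begin{lemma}\label{lem:chart}
Let $t=\dim S<\ell$. There are elements $v_1,\dots,v_r\in S$ with $r\le t$, a polynomial $g\in A$, and $A$-linear maps $\iota\colon A\otimes S\to A^r$ and $\pi\colon A^r\to L$ with the following properties.
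\begin{enumerate}
\item[(a)] The polynomial $g$ and the coordinates of $\iota(v)$, for $v\in S$, have degree at most $t$. Moreover $g(\mathbf x)\ne0$.
\item[(b)] For $v\in S$, the element $g\otimes v-\sum_i\iota(v)_i\otimes v_i$ is an $A$-linear combination of relations.
\item[(c)] The map $\iota$ sends every relation to zero.
\item[(d)] The map $\pi$ sends the $i$th basis vector to $v_i/g(\mathbf x)$, and $\pi\iota(v)=v$ for $v\in S$.
\end{enumerate}
\end{lemma}

We call such data a \emph{chart} of $S$.

\begin{proof}
In a basis $v_1,\dots,v_t$ of $S$, the relations are row vectors whose entries have degree at most one. Let $d$ be the rank of these vectors over the fraction field $A'$ of $A$, and put $r=t-d$. Choose $d$ relations that are independent over $A'$. After reordering the basis, they form a matrix $(B\mid C)$ in which $C$ is a non-singular $d\times d$ matrix. Let $g=\det C$, with $g=1$ if $d=0$.

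Let $\iota(v_i)$ be $g$ times the $i$th basis vector for $i\le r$. For $1\le j\le d$, let $\iota(v_{r+j})$ be the $j$th row of $-\mathrm{adj}(C)B$. All these polynomials have degree at most $d$, so (a) follows from \eqref{eq:generic}. Multiplying $(B\mid C)$ by $\mathrm{adj}(C)$ gives (b).

The quotient of $A'\otimes S$ by the span of all relations has basis $v_1,\dots,v_r$. By (b), the map $\iota/g$ is the quotient map written in this basis. This proves (c). Define $\pi$ as in (d). The evaluation map $A\otimes S\to L$ sends relations to zero, and applying it to (b) gives $\pi\iota(v)=v$.
\end{proof}

\subsection{A filling inequality for ranks}

Call a triple $T\in\cE^3$ \emph{admissible} if there are a subspace $S\le L$ of dimension at most $k$ containing the values of $\curl T$, a chart of $S$, and a triple $\widetilde T\in\Hom(L,A^r)^3$ of degree at most $k$, such that
\[
\pi\widetilde T=T\qquad\text{and}\qquad\curl\widetilde T=\iota\circ\curl T .
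\]
Scalar multiples of admissible triples are admissible. Call a triple a \emph{small gradient} if it equals $\grad Y$ for some $Y\in\cE$ of rank less than $n/5$.

\begin{lemma}\label{lem:fill}
\begin{enumerate}
\item Every triple $T$ with $\|T\|\le4$ is admissible.
\item Every $b\in K^*$ with $\|b\|\le k$ is the curl of an admissible triple.
\item If $T^1,T^2,T^3$ are admissible and $T=T^1+T^2-T^3$ satisfies $\curl T=0$, then $T$ is a small gradient.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $S_0$ be the span of the values of $T$, and take a chart of $S=\sum_{i=0}^3x_iS_0$. Here $\dim S\le16\le k$. For $v\in S_0$, the element $X_i\otimes v-1\otimes x_iv$ is a relation of $S$, so $X_i\iota(v)=\iota(x_iv)$. Hence $\widetilde T=\iota\circ T$ satisfies both conditions.

(2) Take a chart of the span $S$ of the values of $b$. Since $b$ is a curl, $\dv b=0$. This says that for every $v\in L$ the element
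\[
\sum_{i=1}^3X_i\otimes b_i(v)-1\otimes\sum_{i=1}^3b_i(x_iv)
\]
is a relation of $S$. Applying $\iota$ gives $\dv(\iota\circ b)=0$. By Lemma~\ref{lem:koszul}, $\iota\circ b=\curl\widetilde T$ for some $\widetilde T$ of degree at most $k$. The triple $T=\pi\widetilde T$ has $\curl T=\pi\iota b=b$, and it is admissible.

(3) For $j=1,2,3$, let $S_j,r_j,g_j,\iota_j,\pi_j$ and $\widetilde T^j$ witness that $T^j$ is admissible. Let $v^j_1,\dots,v^j_{r_j}$ be the distinguished elements of the $j$th chart. The space $S=S_1+S_2+S_3$ has dimension at most $3k<\ell$, so it has a chart, with maps $\iota$ and $\pi$ and with $r\le3k$. We move the three lifts into this common chart.

Define $A$-linear maps $\theta_j\colon A^{r_j}\to A^r$ by sending the $i$th basis vector to $\iota(v^j_i)$. Every relation of $S_j$ is a relation of $S$. So property (b) for $S_j$ and property (c) for $S$ give the first identity below, and property (d) gives the second:
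\begin{equation}\label{eq:refine}
\theta_j\iota_j(v)=g_j\,\iota(v)\quad(v\in S_j),\qquad\qquad\pi\theta_j=g_j(\mathbf x)\,\pi_j .
\end{equation}
Put $f=g_1g_2g_3$, so that $f(\mathbf x)\ne0$, and let
\[
\widetilde T=g_2g_3\,\theta_1\widetilde T^1+g_1g_3\,\theta_2\widetilde T^2-g_1g_2\,\theta_3\widetilde T^3 .
\]
This triple has degree at most $2k+3k+k=6k$. By \eqref{eq:refine},
\[
\curl\widetilde T=f\cdot(\iota\circ\curl T)=0\qquad\text{and}\qquad\pi\widetilde T=f(\mathbf x)\,T .
\]
By Lemma~\ref{lem:koszul}, $\widetilde T=\grad\widetilde Y$ for some $\widetilde Y$ of degree less than $6k$. Then $T=\grad Y$, where $Y=f(\mathbf x)^{-1}\pi\widetilde Y$. The vectors of degree less than $6k$ in $A^r$ form a space of dimension at most $3k(6k)^3$. So the rank of $Y$ is at most $648k^4\le648n/4096<n/5$.
\end{proof}

\subsection{The local torsor}

Fix $\gamma\in\cE$. For a small gradient, define
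\[
\omega(\grad Y)=-\langle Y,\gamma\rangle\qquad(\operatorname{rank}Y<n/5).
\]

\begin{observation}\label{obs:omega}
The function $\omega$ is well defined, and it respects every linear relation among at most five small gradients.
\end{observation}

\begin{proof}
Suppose that $\sum_{j=1}^5a_j\grad Y_j=0$, where $a_j\in\F$ and each $Y_j$ has rank less than $n/5$. Then $Y=\sum_ja_jY_j$ commutes with multiplication by $x$, so it is multiplication by an element of the field $L$. Its rank is less than $n$, so $Y=0$.
\end{proof}

Let $\cS\le K^*$ with $\|\cS\|\le k$. Define $\cP(\cS)$ to be the set of $\F$-valued functions $\alpha$, on the admissible triples whose curl lies in $\cS$, such that
\begin{equation}\label{eq:local}
\alpha(T^1)+\alpha(T^2)-\alpha(T^3)=\omega(T^1+T^2-T^3)\quad\text{whenever }\curl(T^1+T^2-T^3)=0 .
\end{equation}
The right side is defined, by Lemma~\ref{lem:fill}(3). The restriction maps are given by restricting functions. An element $\varphi\in K$ acts by
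\[
(\varphi\cdot\alpha)(T)=\alpha(T)-\langle T,\varphi\rangle .
\]
This preserves \eqref{eq:local}, because $\langle T,\varphi\rangle$ is a linear function of $\curl T$.

\begin{lemma}\label{lem:torsor}
$\cP$ is a local torsor of radius $k$.
\end{lemma}

\begin{proof}
We first show that $\cP(\cS)$ is non-empty. By Lemma~\ref{lem:fill}(2), we can choose for each $b\in\cS$ an admissible $T_b$ with $\curl T_b=b$. Choosing one on each line and scaling, we arrange that $T_{ab}=aT_b$ for all $a\in\F$. Put
\[
\beta(b,b')=\omega(T_b+T_{b'}-T_{b+b'}).
\]
This function is symmetric, and it vanishes when $b$ and $b'$ lie on a common line. By Observation~\ref{obs:omega} it satisfies the cocycle identity
\[
\beta(b,b')+\beta(b+b',b'')=\beta(b,b'+b'')+\beta(b',b'').
\]
So the rule $(a,b)+(a',b')=(a+a'+\beta(b,b'),\,b+b')$ makes $\F\times\cS$ an Abelian group of exponent $p$. Its projection onto $\cS$ therefore has an additive section, which we write as $b\mapsto(-\alpha_0(b),b)$. Additivity says that
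\[
\alpha_0(b)+\alpha_0(b')-\alpha_0(b+b')=\beta(b,b').
\]
For an admissible $T$ with $b=\curl T\in\cS$, the difference $T-T_b$ is a small gradient, by Lemma~\ref{lem:fill}(3). Put $\alpha(T)=\alpha_0(b)+\omega(T-T_b)$. Let $T^1,T^2,T^3$ be as in \eqref{eq:local}, with curls $b$, $b'$ and $b+b'$. Then
\[
T^1+T^2-T^3=(T_b+T_{b'}-T_{b+b'})+(T^1-T_b)+(T^2-T_{b'})-(T^3-T_{b+b'})
\]
is a relation among five small gradients. Applying $\omega$ to it gives \eqref{eq:local}. Thus $\alpha\in\cP(\cS)$.

Next let $\alpha,\alpha'\in\cP(\cS)$. Their difference $\Delta$ satisfies $\Delta(T^1)+\Delta(T^2)=\Delta(T^3)$ whenever $\curl T^1+\curl T^2=\curl T^3$. In particular $\Delta(0)=0$. Taking $T^2=0$ shows that $\Delta(T)$ depends only on $\curl T$. So $\Delta$ is induced by a linear functional on $\cS$. Every such functional is evaluation at an element of $K$, and so $K$ is transitive on $\cP(\cS)$. Finally, $\varphi$ fixes $\alpha$ if and only if $b(\varphi)=0$ for all $b\in\cS$.
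\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:torsor}]
It remains to identify the twist of $\fA_0$. Let $\bar e$ be a tuple of at most four elements of $E$, and let $S_0$ be the span of their $v$-coordinates. The stabilizer of $\bar e$ in $K$ consists of the $\varphi$ that vanish on $S_0$. The trace pairing identifies $\Hom(S_0,L)^3$ with the dual of $\Hom(L,S_0)^3$. Hence
\[
\supp(\bar e)=\curl\bigl(\Hom(L,S_0)^3\bigr).
\]
In particular $\fA_0$ has width at most $4$, and its twist is defined.

Let $\alpha\in\cP(\supp(\bar e))$. All triples in $\Hom(L,S_0)^3$ are admissible, by Lemma~\ref{lem:fill}(1), and $\alpha$ is additive on them, by \eqref{eq:local}. So there is a unique $\varphi_\alpha\in\Hom(S_0,L)^3$ with
\[
\alpha(T)=\langle T,\varphi_\alpha\rangle\qquad\text{for all }T\in\Hom(L,S_0)^3 .
\]
Restricting $\alpha$ to the support of a subtuple restricts $\varphi_\alpha$. Define $\Psi\colon\fA_0^\cP\to\fA_\gamma$ by
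\[
\Psi\bigl((u,v,z)^\alpha\bigr)=(u+\varphi_\alpha(v),v,z).
\]
This is well defined, because acting by $\varphi\in K$ adds $\varphi(v)$ to $u$ and subtracts it from $\varphi_\alpha(v)$. It is a bijection, because all elements with a given $v$ have the same support and can be written with the same $\alpha$. It preserves and reflects the graph of addition, because $\varphi_\alpha$ is linear.

Now let $\bar e=(e^0,\dots,e^3)$. Conditions \eqref{eq:R1} and \eqref{eq:R2} are the same for $\bar e$ and for $\Psi(\bar e^\alpha)$, so assume that they hold, and put $v=v^0$. Then $S_0$ is spanned by $v,x_1v,x_2v,x_3v$. For a linear functional $\mu$ on $L$, let $Y\in\cE$ be the map $v'\mapsto\mu(v')v$. It has rank at most one, and $\grad Y\in\Hom(L,S_0)^3$. Taking $T^1=\grad Y$ and $T^2=T^3=0$ in \eqref{eq:local} gives
\[
\alpha(\grad Y)=-\langle Y,\gamma\rangle=-\mu(\gamma(v)).
\]
On the other hand,
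\[
\alpha(\grad Y)=\langle\grad Y,\varphi_\alpha\rangle=-\mu\Bigl(\sum_{i=1}^3\bigl(x_i\varphi_{\alpha,i}(v)-\varphi_{\alpha,i}(x_iv)\bigr)\Bigr).
\]
Since $\mu$ is arbitrary, the inner sum equals $\gamma(v)$. So passing from $\bar e$ to $\Psi(\bar e^\alpha)$ adds exactly $\gamma(v^0)$ to the left side of \eqref{eq:R3}. Hence $\bar e\in\cR_0$ if and only if $\Psi(\bar e^\alpha)\in\cR_\gamma$.
\end{proof}

\section{From linear structures to groups}\label{sec:groups}

\subsection{A non-split extension of modules}

For $\gamma\in\cE$, let $M_\gamma=\cR_\gamma\oplus E$. Make it a module of dimension $30n$ over the free algebra $\Lambda=\F\langle y_0,y_1,y_2,y_3\rangle$ by
\[
y_i(\bar e,e)=(0,e^i).
\]
All products $y_iy_j$ act as zero. Let $M''=L\oplus L$, with $y_i(v,v')=(0,x_iv)$. By \eqref{eq:R1}, the map sending $(\bar e,e)$ to the $v$-coordinates of $e^0$ and $e$ is a surjective homomorphism $M_\gamma\to M''$. Its kernel $M'$ does not depend on $\gamma$.

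\begin{lemma}\label{lem:split}
The sequence $0\to M'\to M_\gamma\to M''\to0$ splits if $\gamma=0$, and does not split if $\tr\gamma\ne0$.
\end{lemma}

\begin{proof}
If $\gamma=0$, the elements whose $u$- and $z$-coordinates all vanish form a submodule complementary to $M'$.

Suppose that $f\colon M''\to M_\gamma$ is a splitting. Since $f(0,v)=y_0f(v,0)$ lies in $0\oplus E$, it has the form $(0,(\varphi(v),v,\zeta(v)))$ for linear maps $\varphi$ and $\zeta$. Write $f(v,0)=(\bar e,e)$. Then $(0,e^i)=y_if(v,0)=f(0,x_iv)$, so $u^i=\varphi(x_iv)$. Now \eqref{eq:R3} says that $(\dv\varphi)(v)=\gamma(v)$ for all $v$. Hence $\tr\gamma=0$.
\end{proof}

From now on, fix $\gamma$ with $\tr\gamma\ne0$. By Lemmas~\ref{lem:end} and~\ref{lem:split},
\begin{equation}\label{eq:enddim}
\dim\End_\Lambda(M_\gamma)<\dim\End_\Lambda(M_0).
\end{equation}

\begin{lemma}\label{lem:char}
Let $M$ be an $\F Q$-module in which the fixed subgroup of every $q\in Q\setminus\{1\}$ has index greater than $|Q|$. Then $M$ is the only Abelian subgroup of index $|Q|$ in $M\rtimes Q$. In particular it is characteristic, and $\dim\End_{\F Q}(M)$ is determined by $|Q|$ and the abstract group $M\rtimes Q$.
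\end{lemma}

\begin{proof}
Let $B\ne M$ be another such subgroup, and take $g\in B\setminus M$. Then $g$ centralizes $B\cap M$, which has index at most $|Q|$ in $M$. This contradicts the hypothesis. The algebra $\End_{\F Q}(M)$ consists of the endomorphisms of $M$ that commute with conjugation by the whole group.
\end{proof}

\subsection{Groups of class 2}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Q=\F^4$, and let $q\in Q$ act on $M_0$ and on $M_\gamma$ as $1+\sum_iq_iy_i$. Put
\[
G=M_0\rtimes Q,\qquad H=M_\gamma\rtimes Q,\qquad N=|G|=|H|=p^{30n+4}.
\]
The subgroup $0\oplus E$ is central and contains all commutators, so both groups have class $2$. They are generated by elements of order $p$, so they have exponent $p$ if $p$ is odd.

For $q\ne0$, the element $\sum_iq_ix_i$ of $L$ is non-zero by \eqref{eq:generic}. So $\sum_iq_iy_i$ has rank at least $n>4$ on $M''$, and hence on both modules. Lemma~\ref{lem:char} therefore applies, and \eqref{eq:enddim} shows that $G\not\cong H$.

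The elements of $H$ are the $(\bar e,e,q)\in\cR_\gamma\times E\times\F^4$, with product
\[
(\bar e,e,q)(\bar e',e',q')=\Bigl(\bar e+\bar e',\ e+e'+\sum_iq_ie'^{\,i},\ q+q'\Bigr).
\]
A fixed finite set such as $\F^4$ can be encoded by a fixed number of further coordinates, by identifying tuples that have zeros in the same positions. So one first-order interpretation produces $G$ from $\fA_0$ and $H$ from $\fA_\gamma$. Its componentwise version does the same for pairs. Let $m_0\ge4$ bound the number of variables in both. It depends only on $p$.

Suppose that a computation with $m$ variables separates the groups, or the pairs of groups, within size $N^s\le p^{31sn}$. Prefix it with the interpretation just described. Since $|E|\le N$, the result separates the corresponding inputs of Theorem~\ref{thm:linear} within size $p^{wn/2}$, where $w=62s$. It uses at most $m_0m$ variables. Hence $62m_0ms>k$. As $k=\Omega((\log N)^{1/4})$, the theorem follows for all large $\ell$.
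\end{proof}

With choices, these groups are easy to distinguish. We give a direct argument, so that Corollary~\ref{cor:main} does not depend on \cite{QZ26}. For each $\ell$, take $x$ to be a root of the lexicographically first monic irreducible polynomial of degree $n$ over $\F$. Then the table of $G$ can be constructed in time polynomial in $N$.

\begin{proposition}\label{prop:ptime}
There is an isomorphism-invariant property of groups, decidable in polynomial time, that holds for all the groups $G$ above and fails for all the groups $H$.
\end{proposition}

\begin{proof}
Reject unless the input has order $N=p^{30\ell^3+4}$ for some $\ell$. List its homomorphisms to $\F^4$, of which there are at most $N^4$. Reject unless exactly one of the kernels is an elementary Abelian subgroup $M$ of index $p^4$. By solving a linear system, compute the dimension of the space of endomorphisms of $M$ that commute with conjugation. Accept if it equals $\dim\End_\Lambda(M_0)$. The claim follows from Lemma~\ref{lem:char} and \eqref{eq:enddim}.
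\end{proof}

\subsection{Arbitrary wild quotients}

\begin{proof}[Proof of Theorem~\ref{thm:wild}]
We first reduce from four operators to two, by a standard device. Given a module $M$ over $\overline{\F}\otimes\Lambda$, define operators $X$ and $Y$ on $M^5$ as follows. The operator $X$ is block diagonal, with five distinct scalars. The operator $Y$ has identity blocks just below the diagonal, the blocks $y_0,\dots,y_3$ just above it, and zeros elsewhere. A map between two such modules that commutes with $X$ is block diagonal. If it also commutes with $Y$, then its blocks are equal and commute with the $y_i$. So this construction preserves non-isomorphism.

Compose it with the bimodule given by the wildness of $\overline{\F}Q$. We obtain a homomorphism from $Q$ to the invertible $t\times t$ matrices over $\overline{\F}\otimes\Lambda$, for some $t$, such that the resulting functor $M\mapsto M^t$ preserves non-isomorphism. The finitely many coefficients involved lie in a finite field $\F'$. For a $\Lambda$-module $M$, let $\Phi(M)$ be the resulting $\F'Q$-module $(\F'\otimes M)^t$. The functor $\Phi$ is exact.

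The inequality \eqref{eq:enddim} persists after extending scalars to $\overline{\F}$. So $\Phi(M_\gamma)$ is not isomorphic to $\Phi(M_0)\cong\Phi(M')\oplus\Phi(M'')$, and the sequence
\[
0\to\Phi(M')\to\Phi(M_\gamma)\to\Phi(M'')\to0
\]
does not split over $\F'Q$. It does not split over $\F Q$ either. Indeed, let $(a_i)$ and $(a_i^*)$ be dual bases of $\F'$ over $\F$ for the trace form, so that $\sum_ia_ia_i^*=1$. An $\F Q$-splitting $f$ would give the $\F'Q$-splitting $\xi\mapsto\sum_ia_if(a_i^*\xi)$.

Let $P=(\F Q)^{|Q|}$. Adding $P$ to the first two terms leaves the sequence non-split. Every $q\ne1$ fixes a subgroup of $P$ of index at least $p^{|Q|}>|Q|$. By Lemmas~\ref{lem:end} and~\ref{lem:char}, the groups
\[
G=(\Phi(M_0)\oplus P)\rtimes Q\qquad\text{and}\qquad H=(\Phi(M_\gamma)\oplus P)\rtimes Q
\]
are not isomorphic, and the displayed modules are characteristic subgroups.

The common order of $G$ and $H$ is $N=p^{\Theta(n)}\ge|E|$. As a set, $H$ is a fixed power of $M_\gamma$ times a fixed finite set. Its multiplication is given by fixed expressions in addition and the operators $y_i$, and likewise for $G$. So one first-order interpretation, depending only on $Q$ and $p$, produces $G$ from $\fA_0$ and $H$ from $\fA_\gamma$. We conclude from Theorem~\ref{thm:linear} as before.
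\end{proof}

\section{Conclusion}\label{sec:conclusion}

\subsection{Discussion}

The groups above lie at the easy end of the strategy of \cite{GQ15}. The quotient is fixed and both extensions split, so only the actions have to be compared. With choices, this is a bounded number of instances of module isomorphism, which is in polynomial time \cite{CIK97,BL08}. Our results show that the choices made in such linear-algebraic subroutines cannot be removed.

The construction suggests where they are needed. The $z$-coordinates form a direct summand of $M_0$ and of $M_\gamma$, and this summand has nothing to do with the difference between the two modules. An algorithm that may choose can split it off. But the automorphisms $\sigma_Y$ and $\tau_Z$ move that decomposition to $N^{\Omega(\log N)}$ others. Their commutators then hide from a choiceless algorithm every functional on $K$ of large norm. The Krull--Schmidt theorem makes a decomposition unique up to isomorphism, but it does not single one out.

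Theorem~\ref{thm:wild} concerns only the wild side of the dichotomy. The algorithm of \cite{GQ15} for tame extensions makes choices, and we make no claim here about the choiceless complexity of that case.

\subsection{Open questions}

Our bound does not match the $N^{O(\log N)}$ upper bound.

\begin{question}
Do choiceless computations with a fixed number of variables need size $N^{\Omega(\log N)}$ to decide \GpI?
\end{question}

The only polynomial loss in our proof is the bound $O(k^4)$ in Lemma~\ref{lem:fill}(3), together with the requirement $3k<\ell$ for charts. A complex of the same shape with linear filling bounds, valid up to rank $\Omega(n)$, would give a positive answer. It would be an analogue for matrix rank of a high-dimensional expander.

Our groups are distinguished by solving a linear system over $\F_p$, which leads to a second question.

\begin{question}
Can \GpI be decided by \CPT extended with matrix rank operators, or with witnessed symmetric choice \cite{LS24}?
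\end{question}

\begin{thebibliography}{99}

\bibitem{Ben98}
D.~J. Benson.
\newblock {\em Representations and Cohomology I}.
\newblock Cambridge University Press, 1998.

\bibitem{BGS99}
A.~Blass, Y.~Gurevich, and S.~Shelah.
\newblock Choiceless polynomial time.
\newblock {\em Ann. Pure Appl. Logic}, 100:141--187, 1999.

\bibitem{BGS02}
A.~Blass, Y.~Gurevich, and S.~Shelah.
\newblock On polynomial time computation over unordered structures.
\newblock {\em J. Symbolic Logic}, 67:1093--1125, 2002.

\bibitem{BS20}
J.~Brachter and P.~Schweitzer.
\newblock On the Weisfeiler--Leman dimension of finite groups.
\newblock In {\em LICS}, 2020. arXiv:2003.13745.

\bibitem{BL08}
P.~A. Brooksbank and E.~M. Luks.
\newblock Testing isomorphism of modules.
\newblock {\em J. Algebra}, 320:4020--4029, 2008.

\bibitem{CFI92}
J.-Y. Cai, M.~F\"urer, and N.~Immerman.
\newblock An optimal lower bound on the number of variables for graph identification.
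\newblock {\em Combinatorica}, 12:389--410, 1992.

\bibitem{CH03}
J.~J. Cannon and D.~F. Holt.
\newblock Automorphism group computation and isomorphism testing in finite groups.
\newblock {\em J. Symb. Comput.}, 35:241--267, 2003.

\bibitem{CIK97}
A.~Chistov, G.~Ivanyos, and M.~Karpinski.
\newblock Polynomial time algorithms for modules over finite dimensional algebras.
\newblock In {\em ISSAC}, pages 68--74, 1997.

\bibitem{DRR08}
A.~Dawar, D.~Richerby, and B.~Rossman.
\newblock Choiceless polynomial time, counting and the Cai--F\"urer--Immerman graphs.
\newblock {\em Ann. Pure Appl. Logic}, 152:31--50, 2008.

\bibitem{Eis95}
D.~Eisenbud.
\newblock {\em Commutative Algebra with a View Toward Algebraic Geometry}.
\newblock Springer, 1995.

\bibitem{GKPS15}
E.~Gr\"adel, {\L}.~Kaiser, W.~Pakusa, and S.~Schalth\"ofer.
\newblock Characterising choiceless polynomial time with first-order interpretations.
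\newblock In {\em LICS}, 2015.

\bibitem{GL25}
J.~A. Grochow and M.~Levet.
\newblock On the descriptive complexity of groups without Abelian normal subgroups.
\newblock {\em Log. Methods Comput. Sci.}, 21(4), 2025. arXiv:2209.13725.

\bibitem{GL26}
J.~A. Grochow and M.~Levet.
\newblock On the parallel complexity of group isomorphism via Weisfeiler--Leman.
\newblock {\em J. Comput. Syst. Sci.}, 156:103703, 2026.

\bibitem{GQ15}
J.~A. Grochow and Y.~Qiao.
\newblock Polynomial-time isomorphism test of groups that are tame extensions.
\newblock In {\em ISAAC}, 2015.

\bibitem{GSW21}
M.~Grohe, P.~Schweitzer, and D.~Wiebking.
\newblock Deep Weisfeiler Leman.
\newblock In {\em SODA}, 2021.

\bibitem{LS24}
M.~Lichter and P.~Schweitzer.
\newblock Choiceless polynomial time with witnessed symmetric choice.
\newblock {\em J. ACM}, 71(2), 2024.

\bibitem{Mil78}
G.~L. Miller.
\newblock On the $n^{\log n}$ isomorphism technique.
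\newblock In {\em STOC}, pages 51--58, 1978.

\bibitem{OAI26}
OpenAI.
\newblock Preprint separating choiceless polynomial time with counting from polynomial time, 2026.
\newblock Cited from memory; title and content not verified.

\bibitem{Pag23}
B.~Pago.
\newblock Lower bounds for choiceless polynomial time via symmetric XOR-circuits.
\newblock In {\em MFCS}, 2023.

\bibitem{QZ26}
Qiao and Zhang.
\newblock Preprint giving a polynomial-time algorithm for group isomorphism, 2026, Theorem~9.1.
\newblock As quoted in W.~Zhang, Z.~Wang, and J.~Zhuang, On applications of polynomial-time group isomorphism algorithm, arXiv:2611.18084.

\bibitem{Ros10}
B.~Rossman.
\newblock Choiceless computation and symmetry.
\newblock In {\em Fields of Logic and Computation}, LNCS 6300. Springer, 2010.

\bibitem{Sun23}
X.~Sun.
\newblock Faster isomorphism for $p$-groups of class 2 and exponent $p$.
\newblock In {\em STOC}, 2023. arXiv:2303.15412.

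\end{thebibliography}

\end{document}
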